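\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fj}{\mathfrak{j}}
\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\def\ge{\geqslant}
\def\le{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the Toda lattice]{Soliton resolution for the Toda lattice\\ in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
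We find the long-time behavior of the Toda flow on Hilbert--Schmidt perturbations of the free Jacobi matrix, that is, of all solutions of the Toda lattice with finite energy. Up to an error that tends to zero in the energy norm, every such solution is a sum of solitons, possibly infinitely many, and a free wave with a slowly varying phase correction. The solitons and the amplitude of the free wave are given by the terms of the Killip--Simon sum rule, and every choice of them with finite energy occurs. The proof rests on a bound for Jost solutions near the continuous spectrum that is uniform in time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $J$ be a bounded two-sided Jacobi matrix,
\[
(Jf)_n=b_nf_{n+1}+v_nf_n+b_{n-1}f_{n-1},\qquad b_n>0,\quad v_n\in\R,\quad n\in\Z,
\]
and let $J_0$ be the free matrix, for which $b_n=1/2$ and $v_n=0$. This paper is about the scattering theory of the Toda flow, the basic isospectral evolution of $J$. In the variables of Flaschka \cite{Flaschka}, $b_n=\frac12e^{-r_n/2}$ and $v_n=-\frac12p_n$, it is the equation of motion of a chain of particles with momenta $p_n$ and relative displacements $r_n$:
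\begin{equation}\label{toda}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=e^{-r_{n-1}}-e^{-r_n}.
\end{equation}
We collect the unknowns in one real sequence $u$ by setting $u_{2n}=p_n$ and $u_{2n+1}=r_n$. The energy
\[
H(u)=\sum_{n\in\Z}H_n,\qquad H_n=\tfrac12p_n^2+e^{-r_n}-1+r_n\ge0,
\]
is finite exactly when $u\in\ell^2(\Z)$, or equivalently when $J-J_0$ is Hilbert--Schmidt. It is conserved and controls the $\ell^2$ norm, so each $u(0)\in\ell^2(\Z)$ gives a unique global solution. Our goal is to describe all these solutions as $t\to\infty$.

Two kinds of motion are expected. The first is linear. The linearization of \eqref{toda} is $\dot u_m=u_{m+1}-u_{m-1}$, and the substitution $u_m=i^mf_m$ turns it into the free evolution $e^{2itJ_0}$. It multiplies the Fourier transform $(\mathcal Fu)(\theta)=\sum_mu_me^{-im\theta}$ by $e^{2it\sin\theta}$. The second kind is a soliton. For $\lambda\in\R\setminus[-1,1]$, define $\kappa>0$, $c$ and $E$ by
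\[
\cosh\kappa=|\lambda|,\qquad c=-\sgn(\lambda)\frac{\sinh\kappa}{\kappa},\qquad E(\lambda)=\sinh2\kappa-2\kappa.
\]
For $x\in\R$, let $S(\lambda,x)\in\ell^2(\Z)$ be the sequence with
\begin{equation}\label{soliton}
e^{-r_n}=1+\frac{\sinh^2\kappa}{\cosh^2\kappa(n-x)},\qquad p_n=c\kappa\bigl(\tanh\kappa(n-x)-\tanh\kappa(n-1-x)\bigr).
\end{equation}
Then $S(\lambda,ct)$ solves \eqref{toda} and has energy $E(\lambda)$. Note that $|c|>1$ and that $c$ determines $\lambda$.

We also need the spectral data. Suppose that the essential spectrum of $J$ is $[-1,1]$, and let $\{\lambda_j\}_{j=1}^N$, $0\le N\le\infty$, be its eigenvalues outside this interval. They are simple, and we write $\kappa_j,c_j$ for the corresponding parameters. Let $J_+$ and $J_-$ be the restrictions of $J$ to $\{n\ge0\}$ and $\{n\le-1\}$, with Weyl functions
\[
m_+(\lambda)=\langle(J_+-\lambda)^{-1}\delta_0,\delta_0\rangle,\qquad m_-(\lambda)=\langle(J_--\lambda)^{-1}\delta_{-1},\delta_{-1}\rangle.
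\]
The transmission probability is defined for a.e.\ $\lambda\in(-1,1)$ by
\begin{equation}\label{tau}
\tau(\lambda)=\frac{4b_{-1}^2\Im m_+\,\Im m_-}{|1-b_{-1}^2m_+m_-|^2}(\lambda\pm i0)\in[0,1],
\end{equation}
and we put
\begin{equation}\label{amp}
A(\theta)=2|\sin\theta|\left(\log\frac1{\tau(\cos\theta)}\right)^{1/2}.
\end{equation}
In these terms, the sum rule of Killip and Simon \cite{KS}, in the matrix form of \cite{DKS}, reads
\begin{equation}\label{sumrule}
H(u)=\sum_jE(\lambda_j)+\frac12\|A\|_2^2,\qquad \|A\|_2^2=\frac1{2\pi}\int_{-\pi}^\pi A^2d\theta;
\end{equation}
see Appendix~\ref{app:sum}. Our main result says that the flow carries out this splitting of the energy in physical space. To locate the solitons, we use the primitives of the initial data
\begin{equation}\label{prim}
I_\pm(x)=\int_0^x\bigl(r_{\lfloor y\rfloor}(0)\pm p_{\lfloor y\rfloor}(0)\bigr)dy=o(|x|^{1/2}),\qquad|x|\to\infty.
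\end{equation}

\begin{theorem}\label{thm:main}
Let $u(t)$ solve \eqref{toda} with $u(0)\in\ell^2(\Z)$, and let $\{\lambda_j\}_{j=1}^N$ and $A$ be the spectral data of $J(0)$. There are real numbers $x_j(t)$, integers $N(t)\le N$ with $N(t)\to N$, and smooth, real, odd, $2\pi$-periodic functions $\beta_t$ such that
\begin{equation}\label{resolution}
\lim_{t\to+\infty}\Bigl\|u(t)-\sum_{j\le N(t)}S(\lambda_j,x_j(t))-\mathcal F^{-1}\bigl(e^{2it\sin\theta+i\beta_t(\theta)}A(\theta)\bigr)\Bigr\|_{\ell^2(\Z)}=0.
\end{equation}
Moreover, $\|\beta_t'\|_\infty=o(\sqrt t)$, and $x_j(t)=c_jt+o(\sqrt t)$ for each $j$. More precisely,
\begin{equation}\label{position}
x_j(t)=c_jt+\frac{(\lambda_j+1)I_+\bigl((c_j+1)t\bigr)+(\lambda_j-1)I_-\bigl((c_j-1)t\bigr)}{4c_j\kappa_j^2}+O(t^{1/3}).
\end{equation}
\end{theorem}

No smallness, weighted decay or spectral genericity is assumed. In particular, $J(0)$ may have infinitely many eigenvalues and singular spectrum inside $[-1,1]$. By the symmetry $(p,t)\mapsto(-p,-t)$, there is a resolution as $t\to-\infty$ with the same $\lambda_j$ and the same $A$.

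The bound on $\beta_t'$ means that $\beta_t$ is asymptotically constant on arcs of length $t^{-1/2}$. So the correction only multiplies each wave packet of the free evolution by a unimodular number. Some correction is needed even for rapidly decaying data, where it grows like $\log t$ \cite{KT}. We do not obtain a closed formula for $\beta_t$. For the solitons, the exponent $1/2$ cannot be lowered. Indeed, take $p_n(0)=0$ and $r_n(0)=-(1+|n|)^{-\gamma}$ with $\frac12<\gamma<\frac23$. Trial functions on dyadic intervals show that $N=\infty$. The two terms in the numerator of \eqref{position} have the same sign, so $|x_j(t)-c_jt|$ is of exact order $t^{1-\gamma}$ for every $j$.

Theorem~\ref{thm:main} is a statement of asymptotic completeness. The matching existence statement is that finiteness of the energy is the only restriction on the solitons and on the amplitude.

\begin{theorem}\label{thm:exist}
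Let $\{\lambda_j\}$ be distinct points of $\R\setminus[-1,1]$ with $\sum_jE(\lambda_j)<\infty$, and let $A\in L^2(-\pi,\pi)$ be even and nonnegative. Then some solution of finite energy satisfies the conclusions of Theorem~\ref{thm:main} with these $\{\lambda_j\}$ and $A$.
\end{theorem}

For data with finite moments, the long-time asymptotics of \eqref{toda} is classical. It was derived by Novokshenov and Habibullin \cite{NH}. It was proved by Kamvissis \cite{Kam} in the absence of solitons and by Kr\"uger and Teschl \cite{KT} in general, using the steepest descent method of Deift and Zhou \cite{DZ}. These works give error rates and explicit phases. They need finitely many eigenvalues and a reflection coefficient with some smoothness, and both properties are lost in $\ell^2$. The results in the energy space that we know of concern small perturbations of solitons, as in the work of Mizumachi \cite{Miz}; see also \cite{MP,BHW} for stability in weighted spaces. For the defocusing cubic Schr\"odinger equation, which has no solitons, Chen \cite{Chen} recently proved a generalized form of modified scattering and showed that the usual form with a fixed profile can fail. To our knowledge, soliton resolution for the Toda lattice with arbitrary data of finite energy has not been proved before.

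Our starting point is the linear theory at the same threshold. Deift and Killip \cite{DK} used conserved quantities to prove that square summable perturbations preserve the absolutely continuous spectrum. Bessonov and Denisov \cite{BD2} showed that the Szeg\H o condition is equivalent to scattering for Dirac operators, whose free waves do not disperse. For the dispersive group $e^{itJ}$ on the half-line, Denisov and Young \cite{DY} proved existence and completeness of the wave operators under the Szeg\H o condition and an additional logarithmic condition. We take from \cite{DY} the decomposition into wave packets on arcs of length $t^{-1/2}$, and the principle that estimates on this scale can replace pointwise asymptotics of the eigenfunctions. Such pointwise asymptotics can fail in the Szeg\H o class \cite{Den}.

The proof has three parts. First, we bound the Jost solutions near the spectrum, uniformly in $n$ and $t$, by a function that does not depend on time. This comes from an almost monotone quantity, akin to the entropy function of \cite{BD1}. Second, we rescale the Lax pair at a point $\lambda\in(-1,1)$, in a window of length $\sqrt t$ around the site $-\lambda t$. As in the approach of Eichinger, Luki\'c and Simanek to universality \cite{ELS}, nontangential limits at $\lambda$ are the only regularity used. Liouville's theorem shows that every limit solves an equation in the spectral parameter, namely the parabolic cylinder model of Its \cite{Its}. This identifies a weak limit of the solution in the window and bounds the energy there from below. Third, each eigenvalue carries at least the energy $E(\lambda_j)$ along the ray $n=c_jt$. By \eqref{sumrule}, these lower bounds add up to the whole energy. So they are all attained, and the weak limits are strong. The transition regions near $n=\pm t$ never have to be analyzed.

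We also obtain the limiting distribution of the energy.

\begin{corollary}\label{cor:main}
If $u(0)\in\ell^2(\Z)$ and $\varphi$ is bounded and continuous on $\R$, then
\[
\lim_{t\to+\infty}\sum_n\varphi(n/t)H_n(t)=\sum_j\varphi(c_j)E(\lambda_j)+\frac2\pi\int_{-1}^1\varphi(c)\sqrt{1-c^2}\,\log\frac1{\tau(-c)}\,dc.
\]
Moreover, $\|u(t)\|_\infty\to0$ if and only if the spectrum of $J(0)$ is $[-1,1]$.
\end{corollary}

Section~\ref{sec:jost} contains the estimates on Jost solutions and the local limit, Theorem~\ref{thm:local}. In Section~\ref{sec:main} we prove Theorems~\ref{thm:main} and \ref{thm:exist} and Corollary~\ref{cor:main}. Appendix~\ref{app:sum} derives \eqref{sumrule} and characterizes solitons as minimizers of the energy. Appendix~\ref{app:complex} contains two lemmas from complex analysis.\medskip

\textbf{Notation}
\begin{itemize}
\item $\epsilon_n=\epsilon_n(t)=(p_n^2+r_n^2)^{1/2}$. By conservation of energy, $\sum_n\epsilon_n^2$ is bounded in $t$, $H_n$ is comparable to $\epsilon_n^2$, and $2H_n=\epsilon_n^2+O(\epsilon_n^3)$.
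\item $X\lesssim Y$ means $X\le CY$. Constants may depend on the solution, but never on $n$ or $t$.
\item $\ee_1,\ee_2$ is the standard basis of $\Cx^2$, $\sigma_3=\diag(1,-1)$, and $\sigma_1$ is the matrix that exchanges $\ee_1$ and $\ee_2$.
\item For $Z=(Z_1,Z_2)^T\in\Cx^2$, $[Z]=|Z_1|^2-|Z_2|^2$ and $\fj(Z)=\Im(Z_1\overline{Z_2})$. The group $SU(1,1)$ preserves $[\,\cdot\,]$.
\item For $2\pi$-periodic functions, $\|\cdot\|_2$ is normalized as in \eqref{sumrule}, so that $\mathcal F$ is unitary.
\end{itemize}

\section{Preliminary results on Jost solutions}\label{sec:jost}

Fix a solution of finite energy. Since $p$ and $r$ need not be summable, their primitives enter the asymptotics of the eigenfunctions. Define $q_n(t)$ and $h_n(t)$ by $q_0(0)=h_0(0)=0$ and
\[
q_{n+1}-q_n=r_n,\quad\dot q_n=p_n,\qquad h_{n+1}-h_n=p_n,\quad\dot h_n=1-e^{-r_{n-1}}.
\]
These equations are compatible by \eqref{toda}. Let $q(x,t)$ and $h(x,t)$ be the piecewise linear interpolations in $n$. Their $x$-derivatives are bounded in $L^2(\R)$, so
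\begin{equation}\label{holder}
|q(x,t)-q(x',t)|+|h(x,t)-h(x',t)|\lesssim|x-x'|^{1/2}.
\end{equation}

\begin{lemma}\label{lem:long}
Uniformly in $x\in\R$ and $t\ge1$,
\[
(q\pm h)(x,t)=I_\pm(x\pm t)+O(t^{1/3}).
\]
In particular, $|q_n(t)|+|h_n(t)|=o(\sqrt t)$ uniformly in $|n|\le Ct$, for each $C$.
\end{lemma}

\begin{proof}
We have $q_t(x)=h(x+1)-h(x)$ and $h_t(x)=q(x)-q(x-1)+\nu(x)$, where $\|\nu\|_{L^1(\R)}\lesssim\sum r_n^2\lesssim1$. Let $q^L,h^L$ be the convolutions in $x$ with a smooth bump of integral one and width $L\ge1$. They differ from $q,h$ by $O(L^{1/2})$, and their second $x$-derivatives are $O(L^{-3/2})$. The convolution of $\nu$ is $O(L^{-1})$. Hence
\[
(\partial_t\mp\partial_x)(q^L\pm h^L)=O(L^{-1}).
\]
Integrate along the characteristics and use $(q\pm h)(x,0)=I_\pm(x)$. The total error is $O(L^{1/2}+t/L)$, and we take $L=t^{2/3}$. The last claim follows from \eqref{prim}.
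\end{proof}

In terms of $X_n=(\psi_n,2b_{n-1}\psi_{n-1})^T$, the equations $J\psi=\lambda\psi$ and $\dot\psi_n=b_n\psi_{n+1}-b_{n-1}\psi_{n-1}$ of the Lax pair take the form $X_{n+1}=T_nX_n$ and $\dot X_n=C_nX_n$, where
\[
T_n=e^{r_n\sigma_3/2}\begin{pmatrix}2\lambda+p_n&-1\\1&0\end{pmatrix},\qquad
C_n=\begin{pmatrix}\lambda+p_n/2&-1\\e^{-r_{n-1}}&-\lambda-p_n/2\end{pmatrix}.
\]
The compatibility condition $\dot T_n=C_{n+1}T_n-T_nC_n$ follows directly from \eqref{toda}. We diagonalize the free system by putting
\[
\lambda=\cos\theta,\qquad X_n=KY_n,\qquad K=\begin{pmatrix}1&1\\e^{-i\theta}&e^{i\theta}\end{pmatrix},\qquad\theta\in\Cx\setminus\pi\Z.
\]
Let $F_n(t,\theta)$ be the matrix solution of
\begin{equation}\label{lax}
Y_{n+1}=K^{-1}T_nK\,Y_n,\qquad\dot Y_n=K^{-1}C_nK\,Y_n
\end{equation}
with $F_0(0,\theta)=I$. It is analytic in $\theta$, and
\begin{equation}\label{symm}
\det F_n=1,\qquad F_n(t,\theta)=\sigma_1\overline{F_n(t,\bar\theta)}\sigma_1.
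\end{equation}
In particular, $F_n\in SU(1,1)$ for real $\theta$. Introduce the phase
\begin{equation}\label{phase}
\Omega_n(t,\theta)=n\theta+t\sin\theta-\frac{h_n(t)+q_n(t)\cos\theta}{2\sin\theta}
\end{equation}
and its increment
\[
d_n=\Omega_{n+1}-\Omega_n=\theta-\frac{p_n+r_n\cos\theta}{2\sin\theta}.
\]
Expanding $T_n$ to first order in $(p_n,r_n)$, we find $K^{-1}T_nK=e^{id_n\sigma_3}G_n$ with
\begin{equation}\label{Gn}
G_n=I+\frac1{2i\sin\theta}\begin{pmatrix}0&p_n+r_ne^{-i\theta}\\-p_n-r_ne^{i\theta}&0\end{pmatrix}+O(\epsilon_n^2).
\end{equation}
The error is analytic in $\theta$ and locally uniform on $\Cx\setminus\pi\Z$, so \eqref{Gn} can be differentiated in $\theta$. For real $\theta$, we have $G_n\in SU(1,1)$.

The next lemma is of Hartman--Wintner type; compare \cite{DS}. We include the proof because uniformity in time matters.

\begin{lemma}\label{lem:jost}
For $\Im\theta>0$, the system \eqref{lax} has unique solutions $Y_n^\pm=e^{\pm i\Omega_n}Z_n^\pm$ such that, for each $t$,
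\[
\lim_{n\to+\infty}Z_n^+=\ee_1,\qquad\lim_{n\to-\infty}Z_n^-=\ee_2.
\]
They are analytic in $\theta$, and $\sup_{n,t}|Z_n^\pm(t,\theta)|<\infty$. The function $\Delta(\theta)=\det(Z_n^+,Z_n^-)$ is independent of $n$ and $t$, and
\begin{equation}\label{otherend}
\lim_{n\to-\infty}Z_n^+=\Delta\ee_1,\qquad\lim_{n\to+\infty}Z_n^-=\Delta\ee_2.
\end{equation}
\end{lemma}

\begin{proof}
The first equation in \eqref{lax} reads
\begin{equation}\label{Zrec}
Z_{n+1}^+=\diag(1,e^{-2id_n})G_nZ_n^+,\qquad Z_{n+1}^-=\diag(e^{2id_n},1)G_nZ_n^-.
\end{equation}
We treat $Z^+$. For $Z^-$, one exchanges the two components and the direction of $n$. The constants in this proof are locally uniform in $\theta$. By \eqref{Gn},
\[
Z_n=\begin{pmatrix}1+O(\epsilon_n^2)&O(\epsilon_n)\\O(\epsilon_n)&e^{2i\theta}+O(\epsilon_n)\end{pmatrix}Z_{n+1}.
\]
Let $\varrho=|e^{2i\theta}|<1$. This matrix maps a vector $Z$ to one of squared length at most
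\[
|Z_1|^2+\varrho^2|Z_2|^2+C\epsilon_n|Z_2||Z|+C\epsilon_n^2|Z|^2\le(1+C'\epsilon_n^2)|Z|^2.
\]
So the solution that equals $\ee_1$ at a site $n'$ is bounded on $n\le n'$, uniformly in $n'$ and $t$. The second row and then the first row give
\begin{equation}\label{tails}
|Z_{n,2}|\lesssim\sum_{m\ge n}\varrho^{m-n}\epsilon_m,\qquad|Z_{n,1}-1|\lesssim\sum_{m\ge n}\epsilon_m^2.
\end{equation}
For fixed $t$, Montel's theorem gives an analytic limit $Z^+$ along a sequence $n'\to\infty$, with the same bounds. By \eqref{holder}, $Y_n^+$ decays exponentially as $n\to+\infty$. Two decaying solutions have zero determinant, which proves uniqueness.

To check the time equation, put $\widetilde Z_n(t)=e^{-i\Omega_n(t)}F_n(t)Y_0^+(0)$. Then $\widetilde Z_n(0)=Z_n^+(0)$ and $\partial_t\widetilde Z_n=(K^{-1}C_nK-i\dot\Omega_n)\widetilde Z_n$. As $n\to+\infty$, the matrix in this equation tends boundedly to $\diag(0,-2i\sin\theta)$. Hence $\widetilde Z_n(t)\to\ee_1$, and $\widetilde Z=Z^+$ by uniqueness.

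Finally, $\Delta=\det(Y_n^+,Y_n^-)$ is constant because $\det F_n=1$. By \eqref{tails}, $Z_{n,2}^+\to0$ as $n\to-\infty$. Computing $\Delta$ in this limit gives \eqref{otherend}.
\end{proof}

The bound just obtained deteriorates quickly as $\Im\theta\to0$. The following estimate replaces it near the spectrum.

\begin{lemma}\label{lem:flux}
Let $\mathcal I\subset(0,\pi)$ be a compact interval. There is $\eta_0>0$ such that, for $\Re\theta\in\mathcal I$ and $0<\eta=\Im\theta\le\eta_0$,
\begin{equation}\label{flux}
|\Delta(\theta)|\gtrsim1,\qquad|Z_n^\pm(t,\theta)|\gtrsim1,\qquad\sum_{n\in V}|Z_n^\pm(t,\theta)|^2\lesssim|\Delta(\theta)|^2(\#V+\eta^{-1})
\end{equation}
for all $n$, all $t$ and all finite sets $V\subset\Z$. The constants do not depend on $\theta$.
\end{lemma}

\begin{proof}
We start with $Z=Z^+$ and compare two quadratic forms. The first is $[Z_n]$. The matrix $G_n^*\sigma_3G_n-\sigma_3$ vanishes for $\eta=0$. By \eqref{Gn}, its derivative in $\eta$ has diagonal entries $O(\epsilon_n^2)$ and off-diagonal entries $O(\epsilon_n)$. Therefore
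\[
\bigl|[G_nZ_n]-[Z_n]\bigr|\lesssim\eta\bigl(\epsilon_n|Z_{n,1}||Z_{n,2}|+\epsilon_n^2|Z_n|^2\bigr).
\]
By \eqref{Zrec},
\[
[Z_{n+1}]=[G_nZ_n]-(e^{4\Im d_n}-1)|(G_nZ_n)_2|^2,\qquad\Im d_n=\eta(1+O(\epsilon_n)).
\]
Also, $|(G_nZ_n)_2|^2\ge\frac12|Z_{n,2}|^2-C\epsilon_n^2|Z_n|^2$ and $|Z_n|^2=[Z_n]+2|Z_{n,2}|^2$. Combining these facts, we find $\epsilon_*>0$ such that
\begin{equation}\label{mono}
[Z_n]-[Z_{n+1}]\ge\frac\eta2|Z_{n,2}|^2-C\eta\epsilon_n^2[Z_n]\qquad\text{if }\epsilon_n\le\epsilon_*.
\end{equation}

The second form is used to cross the sites where $\epsilon_n$ is not small. Let $X_n=KY_n^+$, with first component $\psi_n$. The recurrence gives $\fj(X_{n+1})-\fj(X_n)=2\Im\lambda\,|\psi_n|^2$, where $\Im\lambda=-\sin(\Re\theta)\sinh\eta$. Hence
\begin{equation}\label{iota}
\iota_n:=\frac{\fj(KZ_n)}{\sin(\Re\theta)}=2\sinh\eta\;e^{2\Im\Omega_n}\sum_{m\ge n}|\psi_m|^2>0.
\end{equation}
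For real $\theta$, one has $\fj(KZ)=[Z]\sin\theta$ for all $Z\in\Cx^2$. Moreover, $|Y_m^+|\lesssim|\psi_m|+|\psi_{m+1}|$. It follows that
\begin{equation}\label{iotaprop}
|\iota_n-[Z_n]|\lesssim\eta|Z_n|^2,\qquad\iota_{n+1}\lesssim\iota_n,\qquad\iota_n\gtrsim\eta e^{2\Im\Omega_n}\sum_{m\ge n}|Y_m^+|^2\ge\eta|Z_n|^2.
\end{equation}

Let $L\ge1/\epsilon_*$ be a large integer and $\eta_0=1/L$. Call a site $n$ regular if $\epsilon_m\le1/L$ whenever $|m-n|\le L$. Since $|Y_{m+1}^+|\ge e^{-C(\eta+\epsilon_m)}|Y_m^+|$, the last bound in \eqref{iotaprop} gives $\iota_n\gtrsim L\eta|Z_n|^2$ at regular sites, with a constant independent of $L$. We can thus fix $L$ so that
\[
\iota_n/2\le[Z_n]\le2\iota_n\qquad\text{for regular }n.
\]
There are at most $(2L+1)L^2\sum\epsilon_n^2\lesssim1$ sites that are not regular. So the regular sites form a bounded number of intervals.

On each of these intervals, \eqref{mono} gives $[Z_{n+1}]\le(1+C\epsilon_n^2)[Z_n]$, and hence $\iota_{n'}\lesssim\iota_n$ for $n\le n'$. For the remaining steps, whose number is bounded, we use $\iota_{n+1}\lesssim\iota_n$. Thus $\iota_{n'}\lesssim\iota_n$ for all $n\le n'$. Since $[Z_n]$ tends to $1$ at $+\infty$ and to $|\Delta|^2$ at $-\infty$,
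\[
1\lesssim\iota_n\lesssim|\Delta|^2,\qquad n\in\Z.
\]
As $\iota_n\lesssim|Z_n|^2$, the first two bounds in \eqref{flux} follow.

By \eqref{iotaprop}, both $|[Z_n]|$ and $\eta|Z_n|^2$ are $O(|\Delta|^2)$ at every site. Sum \eqref{mono} over each interval of regular sites, and use $\eta|Z_n|^2\lesssim|\Delta|^2$ at the other sites. This gives $\eta\sum_{n\in\Z}|Z_{n,2}|^2\lesssim|\Delta|^2$. The third bound now follows from $|Z_n|^2=[Z_n]+2|Z_{n,2}|^2$.

For $Z=Z^-$, the second recurrence in \eqref{Zrec} gives, in the same way,
\[
[Z_n]-[Z_{n+1}]\ge\frac\eta2|Z_{n,1}|^2+C\eta\epsilon_n^2[Z_n]
\]
for small $\epsilon_n$ and $\eta$. In place of \eqref{iota}, we use
\[
-\frac{\fj(KZ_n)}{\sin(\Re\theta)}=2\sinh\eta\;e^{-2\Im\Omega_n}\sum_{m<n}|\psi_m|^2>0,
\]
together with $|Y_m^-|\lesssim|\psi_{m-1}|+|\psi_{m-2}|$. The argument then applies to $-[Z_n]$ with the direction of $n$ reversed.
\end{proof}

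Let $\Gamma(\theta)$ be the matrix with columns $Y_0^+(0,\theta)$ and $Y_0^-(0,\theta)$. Then $\det\Gamma=\Delta$ and
\begin{equation}\label{factor}
F_n(t,\theta)=(Z_n^+,Z_n^-)\,e^{i\Omega_n\sigma_3}\,\Gamma(\theta)^{-1},\qquad\Im\theta>0.
\end{equation}

\begin{corollary}\label{cor:bdry}
For a.e.\ $\theta_0\in(0,\pi)$, the matrix $\Gamma$ has an invertible nontangential limit $\Gamma_0$ at $\theta_0$, and
\begin{equation}\label{taugamma}
\tau(\cos\theta_0)=-\frac{[\Gamma_0\ee_1][\Gamma_0\ee_2]}{|\det\Gamma_0|^2}.
\end{equation}
Moreover, there is $C=C(\theta_0)$ such that, for all small $\zeta$ with $\Im\zeta>0$,
\begin{equation}\label{harnack}
\|\Gamma(\theta_0+\zeta)\|+\|\Gamma(\theta_0+\zeta)^{-1}\|+|\Delta(\theta_0+\zeta)|\le e^{C|\zeta|/\Im\zeta}.
\end{equation}
\end{corollary}

\begin{proof}
Work in the rectangle of Lemma~\ref{lem:flux}. Put $X^\pm=KY_0^\pm(0,\theta)$ and $f^\pm=X_1^\pm\pm iX_2^\pm$. We saw that $\pm\fj(X^\pm)>0$, so
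\[
|f^\pm|^2=|X^\pm|^2\pm2\fj(X^\pm)\ge|X^\pm|^2\gtrsim1.
\]
Thus $1/f^\pm$ and $X^\pm/f^\pm$ are bounded analytic functions. They have nontangential limits a.e.\ on $\mathcal I$, and the limits of $1/f^\pm$ are a.e.\ nonzero. Fix such a point $\theta_0$ inside $\mathcal I$. Then $\Gamma_0$ exists, and it is invertible because $|\Delta|\gtrsim1$.

For a suitable constant $C_0$, the harmonic function $P=\log|f^\pm|+C_0$ is positive. It is bounded at the points $\theta_*=\theta_0+\Re\zeta+i|\zeta|$, which approach $\theta_0$ nontangentially. Harnack's inequality in the disk of radius $|\zeta|$ about $\theta_*$ gives $P(\theta_0+\zeta)\le2P(\theta_*)|\zeta|/\Im\zeta$. This bounds $\Gamma$ and $\Delta$. Since $\|\Gamma^{-1}\|=\|\Gamma\|/|\Delta|$, we get \eqref{harnack}.

The solutions $Y^\pm$ are square summable at $\pm\infty$. Hence $m_+=-2X_1^+/X_2^+$ and $m_-=-X_2^-/(2b_{-1}^2X_1^-)$, and the quotient in \eqref{tau} equals
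\[
-4\,\fj(X^+)\fj(X^-)/|\det(X^+,X^-)|^2.
\]
At $\theta_0$ we have $\fj(KZ)=[Z]\sin\theta_0$ and $|\det K|=2\sin\theta_0$. This proves \eqref{taugamma}.
\end{proof}

A linear wave packet with frequency $\theta$ is located near $n=-t\cos\theta$ and has width $\sqrt t$. We now describe the nonlinear solution in such a window.

\begin{definition}
For $\theta\in(0,\pi)$, $t\ge1$ and $R\ge1$, put
\[
y_n=\frac{n+t\cos\theta}{\sqrt t},\qquad W_R=\{n\in\Z:|y_n|\le R\},\qquad B(\theta)=\frac{A(\theta)}{\sqrt{\pi\sin\theta}}.
\]
We use $y_n$ for half-integer $n$ as well. For a real sequence $f$, let
\[
\|f\|_{R,t,\theta}^2=\frac{\sqrt t}{2R}\sum_{n\in W_R}(f_{2n}^2+f_{2n+1}^2),\qquad
\delta_R(f;t,\theta)=\min_{\beta\in\R}\|f-\chi^\beta\|_{R,t,\theta},
\]
where
\[
\chi_m^\beta=\frac{B(\theta)}{\sqrt t}\cos\Bigl(m\theta+\frac{y_{m/2}^2}{\sin\theta}+\beta\Bigr).
\]
The normalized energy in the window is $D_R(t,\theta)=\frac{\sqrt t}{2R}\sum_{n\in W_R}2H_n(t)$.
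\end{definition}

\begin{theorem}\label{thm:local}
For a.e.\ $\theta_0\in(0,\pi)$ and every $R\ge1$, the following hold.

{\rm(a)} $\liminf_{t\to+\infty}D_R(t,\theta_0)\ge B(\theta_0)^2$.

{\rm(b)} If $t_k\to+\infty$ and $D_R(t_k,\theta_0)\to B(\theta_0)^2$, then $\delta_R(u(t_k);t_k,\theta_0)\to0$.
\end{theorem}

\begin{proof}
Let $\theta_0\ne\pi/2$ be as in Corollary~\ref{cor:bdry}. Write $s=\sin\theta_0$, $B=B(\theta_0)$, $W=W_R$ and $\Omega_n^0=\Omega_n(t,\theta_0)\in\R$. For both claims, it suffices to consider a sequence $t=t_k\to+\infty$ along which $D_R$ is bounded, and we may pass to subsequences. Then
\begin{equation}\label{small}
\sum_{n\in W}\epsilon_n^2\lesssim t^{-1/2},\qquad\sum_{n\in W}\epsilon_n\lesssim1,\qquad D_R=\|u(t)\|_{R,t,\theta_0}^2+o(1).
\end{equation}

\emph{Step 1: a normal family.} For $y\in[-R,R]$, let $n=n(y)$ be a site of $W$ for which $y_n$ is nearest to $y$. Put $\theta=\theta_0+z/\sqrt t$ and
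\[
\Phi_k(y,z)=e^{-i\Omega_n^0\sigma_3}F_n(t,\theta).
\]
On any given disk, $\Phi_k$ is analytic in $z$ for large $k$, and it has the properties \eqref{symm}. By \eqref{phase}, Taylor's formula and Lemma~\ref{lem:long},
\begin{equation}\label{phaselim}
\Omega_n(t,\theta)-\Omega_n^0\to yz-sz^2/2,
\end{equation}
uniformly in $y$ and locally uniformly in $z$. For $\Im z>0$, formula \eqref{factor} gives
\begin{equation}\label{PhiM}
\Phi_k=M_ke^{i(\Omega_n(t,\theta)-\Omega_n^0)\sigma_3}\Gamma(\theta)^{-1},\qquad M_k=e^{-i\Omega_n^0\sigma_3}(Z_n^+,Z_n^-)e^{i\Omega_n^0\sigma_3}.
\end{equation}

To bound $M_k$, let $\eta=\Im z/\sqrt t$. Choose an interval $V\subset W$ that contains $n$ and has length comparable to $\min(\sqrt t,\eta^{-1})$. By \eqref{Zrec}, $|Z_m^\pm|$ changes in one step by a factor $e^{O(\eta+\epsilon_m)}$. By \eqref{small}, its values on $V$ are therefore comparable. Now \eqref{flux} and \eqref{harnack} give
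\begin{equation}\label{Mbound}
\|M_k(y,z)\|\le C\bigl(1+(\Im z)^{-1/2}\bigr)e^{C|z|/\Im z}.
\end{equation}
This holds on any bounded part of the upper half-plane once $k$ is large, and $C$ does not depend on that part.

By \eqref{phaselim}--\eqref{Mbound}, \eqref{harnack} and the symmetry \eqref{symm}, on each disk we have a bound $\|\Phi_k(y,z)\|\le e^{C'/|\Im z|}$ for large $k$. Lemma~\ref{lem:levinson}, after a dilation, shows that $\Phi_k$ is locally bounded in $z\in\Cx$, uniformly in $y$ and $k$.

\emph{Step 2: the equation in $y$.} Define
\[
g_k(y)=\frac{\sqrt t}{2is}\,e^{-2i\Omega_n^0}(p_n+r_ne^{-i\theta_0}),\qquad Q_k=\begin{pmatrix}0&g_k\\\overline{g_k}&0\end{pmatrix}.
\]
By \eqref{small}, the $g_k$ are bounded in $L^2(-R,R)$, so we may assume that they converge weakly to some $g$. Let $Q$ be the corresponding matrix. By \eqref{Gn}, passing from $n$ to $n+1$ multiplies $\Phi_k$ on the left by
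\[
I+t^{-1/2}\bigl(iz\sigma_3+Q_k(y_n)\bigr)+O(\epsilon_n^2+t^{-1}).
\]
The sum of the errors over $W$ tends to zero. In particular,
\[
\|\Phi_k(y,z)-\Phi_k(y',z)\|\lesssim|y-y'|^{1/2}+o(1)
\]
for bounded $z$. By the theorems of Arzel\`a--Ascoli and Montel, a subsequence converges, uniformly in $y$ and locally uniformly in $z$, to a function $\Phi(y,z)$ that is entire in $z$. We can pass to the limit in the summed recurrence, since $\Phi_k$ converges uniformly and $Q_k$ weakly. So $\Phi$ is absolutely continuous in $y$ and
\begin{equation}\label{dirac}
\partial_y\Phi=(iz\sigma_3+Q(y))\Phi.
\end{equation}
The limit again has the properties \eqref{symm}.

For fixed $z$ with $\Im z>0$, the point $\theta$ tends to $\theta_0$ nontangentially. Hence $M_k$ converges to
\begin{equation}\label{Mdef}
M(y,z)=\Phi(y,z)\Gamma_0e^{-i(yz-sz^2/2)\sigma_3}.
\end{equation}
This matrix satisfies \eqref{Mbound} in the whole upper half-plane, and $\det M=\det\Gamma_0\ne0$.

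\emph{Step 3: the equation in $z$.} The matrix $\Lambda=(\partial_z\Phi)\Phi^{-1}$ is entire in $z$ and has zero trace. By \eqref{Mdef},
\begin{equation}\label{Lambda}
\Lambda=(\partial_zM)M^{-1}+i(y-sz)M\sigma_3M^{-1},\qquad\Im z>0.
\end{equation}
We apply \eqref{Mbound} and Cauchy's estimate on the disk of radius $\Im z/2$ about $z$, and then use the symmetry. The result is
\[
\|\Lambda(y,z)\|\le|z|e^{C|z|/|\Im z|},\qquad|z|\ge2.
\]
For $\varrho\ge4$, apply Lemma~\ref{lem:levinson} to the entries of $\varrho^{-1}\Lambda(y,\pm\varrho+\varrho z/2)$. It gives $\|\Lambda\|\lesssim\varrho$ within distance $\varrho/4$ of the points $\pm\varrho$. On the rest of the circle $|z|=\varrho$, the same bound holds because $|\Im z|\gtrsim\varrho$. By Liouville's theorem, $\Lambda$ is a polynomial in $z$ of degree at most one.

To find the leading coefficient, take $z=i\varrho$ with $\varrho\to\infty$. On this ray $M$ is bounded and $\partial_zM=O(1/\varrho)$. By \eqref{dirac}, $\partial_yM=iz(\sigma_3M-M\sigma_3)+QM$. So, for $|y|<R$,
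\[
M_{21}(y)=e^{-2\varrho(R-y)}M_{21}(R)-\int_y^Re^{-2\varrho(y'-y)}\overline{g(y')}M_{11}(y')dy'\to0.
\]
Integrating from $-R$ instead, we get $M_{12}(y)\to0$. Thus $M\sigma_3M^{-1}\to\sigma_3$, and \eqref{Lambda} gives $\Lambda=-isz\sigma_3+\Lambda_0(y)$.

Differentiating \eqref{dirac} in $z$, we obtain
\[
\partial_y\Lambda=i\sigma_3+(iz\sigma_3+Q)\Lambda-\Lambda(iz\sigma_3+Q).
\]
The coefficient of $z$ shows that $\Lambda_0+sQ$ is diagonal for a.e.\ $y$. So we may take $g$ absolutely continuous, and
\begin{equation}\label{weber0}
\Lambda(y,z)=i(\alpha(y)-sz)\sigma_3-sQ(y).
\end{equation}
Here $\alpha$ is real, because $\Phi\in SU(1,1)$ for real $z$. The constant term gives
\begin{equation}\label{ode}
\alpha'=1,\qquad g'=2i\alpha g/s.
\end{equation}

Now apply Lemma~\ref{lem:weber} to $\Psi(z)=\Phi(0,z)\Gamma_0$. Its hypotheses hold by \eqref{weber0}, \eqref{Mdef} and \eqref{Mbound}. Since $\Phi(0,0)\in SU(1,1)$, the lemma and \eqref{taugamma} give
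\[
\alpha(0)=0,\qquad\tau(\cos\theta_0)=e^{-\pi s|g(0)|^2}.
\]
Together with \eqref{ode} and \eqref{amp}, this shows that $\gamma:=2isg$ has the form
\begin{equation}\label{chirp}
\gamma(y)=\gamma(0)e^{iy^2/s},\qquad|\gamma(0)|=B.
\end{equation}

\emph{Step 4: the energy in the window.} For $n\in W$, set
\[
\widetilde u_{2n}=t^{-1/2}\Re\bigl(\gamma(y_n)e^{2i\Omega_n^0}\bigr),\qquad
\widetilde u_{2n+1}=t^{-1/2}\Re\bigl(\gamma(y_n)e^{2i\Omega_n^0+i\theta_0}\bigr).
\]
Write $\Omega_n^0=n\theta_0+w_n$. By \eqref{small}, $|w_n-w_{n'}|\lesssim|y_n-y_{n'}|^{1/2}$ on $W$. So $\gamma(y_n)e^{2iw_n}$ is equicontinuous as a function of $y_n$, while $e^{2i\theta_0}\ne1$ and $e^{4i\theta_0}\ne1$. Approximating by step functions and summing geometric series, we get
\begin{equation}\label{osc}
t^{-1/2}\sum_{n\in V}\bigl(\gamma(y_n)e^{2i\Omega_n^0}\bigr)^l\to0,\qquad l=1,2,
\end{equation}
uniformly over intervals $V\subset W$. The case $l=2$ gives $\|\widetilde u\|_{R,t,\theta_0}^2\to B^2$. The inner product of $u$ and $\widetilde u$ that corresponds to this norm is
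\[
\frac1{2R}\Re\int_{-R}^R\overline{\gamma(y)}\,2isg_k(y)\,dy+o(1)\to B^2.
\]
Consequently,
\[
D_R(t,\theta_0)=B^2+\|u(t)-\widetilde u\|_{R,t,\theta_0}^2+o(1).
\]
This proves (a).

Under the assumption of (b), we have $\|u(t)-\widetilde u\|_{R,t,\theta_0}\to0$. By the Cauchy--Schwarz inequality and \eqref{osc} with $l=1$, the sums of $p_n$ and of $r_n$ over intervals $V\subset W$ then tend to zero uniformly. So the oscillation of $w_n$ on $W$ tends to zero. By \eqref{chirp}, $\|\widetilde u-\chi^\beta\|_{R,t,\theta_0}\to0$ for suitable $\beta=\beta(k)$, and (b) follows.
\end{proof}

\section{Soliton Resolution and Existence of Prescribed Asymptotics}\label{sec:main}

Theorem~\ref{thm:local} accounts for the continuous spectrum. For the eigenvalues, we need to know where the eigenvectors are at time $t$.

\begin{lemma}\label{lem:eigen}
For each $j$ and $t\ge1$, there are an integer $n_j(t)$ and a unit vector $\psi(t)$ such that
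\[
J(t)\psi(t)=\lambda_j\psi(t),\qquad|\psi_n(t)|\le C_je^{-\kappa_j|n-n_j(t)|/2}.
\]
Formula \eqref{position} holds with $n_j(t)$ in place of $x_j(t)$.
\end{lemma}

\begin{proof}
We drop the index $j$ from $\lambda,\kappa,c$. Take $\theta=i\kappa$ if $\lambda>1$ and $\theta=\pi+i\kappa$ if $\lambda<-1$. Then $\cos\theta=\lambda$ and $\sin\theta=-ic\kappa$, so
\begin{equation}\label{imomega}
\Im\Omega_n(t,\theta)=\kappa(n-ct)-\frac{h_n(t)+\lambda q_n(t)}{2c\kappa}.
\end{equation}
At $t=0$, both $Y^+$ and $Y^-$ are multiples of the solution given by the eigenvector. Since they solve \eqref{lax}, they are proportional for all $t$, with a fixed constant. Lemma~\ref{lem:jost} now gives
\[
|Y_n^+(t)|\lesssim e^{-|\Im\Omega_n(t,\theta)|}.
\]
The sequence \eqref{imomega} has bounded increments and tends to $\pm\infty$ as $n\to\pm\infty$. Choose $n_j(t)$ so that $|\Im\Omega_{n_j}|\lesssim1$. By \eqref{holder},
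\begin{equation}\label{lower}
|\Im\Omega_n|\ge\kappa|n-n_j|/2-C,\qquad n\in\Z.
\end{equation}
So the first component $\psi_n$ of $KY_n^+$ is an eigenvector with the required decay. Its norm is constant, since $\dot\psi_n=b_n\psi_{n+1}-b_{n-1}\psi_{n-1}$ is a skew-symmetric equation, and we normalize it.

Taking $n=\lfloor ct\rfloor$ in \eqref{lower} and using Lemma~\ref{lem:long}, we get $|n_j-ct|\lesssim\sqrt t$. Then \eqref{imomega} and \eqref{holder} give
\[
n_j=ct+\frac{(h+\lambda q)(ct,t)}{2c\kappa^2}+O(t^{1/4}).
\]
It remains to write $2(h+\lambda q)=(\lambda+1)(q+h)+(\lambda-1)(q-h)$ and to apply Lemma~\ref{lem:long} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d\mu=\sin\theta\,d\theta$ on $(0,\pi)$. For $R\ge1$, put
\[
\vartheta_n=\frac{\sqrt t}{2R}\,\mu\{\theta:n\in W_R\}.
\]
Then $0\le\vartheta_n\le1$, and $\vartheta_n=0$ for $|n|>t+R\sqrt t$. Moreover,
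\begin{equation}\label{fubini}
\int D_R\,d\mu=2\sum_n\vartheta_nH_n,\qquad\int\|f\|_{R,t,\theta}^2\,d\mu=\sum_n\vartheta_n(f_{2n}^2+f_{2n+1}^2),
\end{equation}
and $\int B^2d\mu=\|A\|_2^2$.

\emph{Step 1: counting the energy.} Take any sequence of times tending to $+\infty$. After passing to a subsequence, for each $j$ the translates $\{u_{m+2n_j(t)}(t)\}_m$ converge pointwise to some $u^{(j)}\in\ell^2(\Z)$. By Lemma~\ref{lem:eigen}, the translated eigenvectors form a precompact set in $\ell^2(\Z)$. So $\lambda_j$ is an eigenvalue of the Jacobi matrix of $u^{(j)}$, and Lemma~\ref{lem:min} gives $H(u^{(j)})\ge E(\lambda_j)$.

The velocities $c_j$ are distinct and $|c_j|>1$. Hence, for fixed $L$ and large $t$, any finitely many of the sets $\{|n-n_j(t)|\le L\}$ are disjoint from each other and from the support of $\vartheta$. We use this first, then Theorem~\ref{thm:local}(a) with Fatou's lemma, and finally \eqref{sumrule}:
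\begin{align*}
H(u)&\ge\sum_jH(u^{(j)})+\frac12\limsup\int D_R\,d\mu\\
&\ge\sum_jE(\lambda_j)+\frac12\liminf\int D_R\,d\mu\ge\sum_jE(\lambda_j)+\frac12\|A\|_2^2=H(u).
\end{align*}
All these inequalities are therefore equalities. Since the sequence of times was arbitrary, there are two consequences.

First, $\int D_R\,d\mu\to\int B^2d\mu$. By Theorem~\ref{thm:local}(a) and dominated convergence, the positive part of $B^2-D_R$ tends to zero in $L^1(\mu)$. Hence
\begin{equation}\label{L1}
D_R(t,\cdot)\to B^2\quad\text{in }L^1(\mu).
\end{equation}
Every sequence of times thus has a subsequence along which $D_R\to B^2$ a.e. By Theorem~\ref{thm:local}(b),
\begin{equation}\label{inmeasure}
\delta_R(u(t);t,\cdot)\to0\quad\text{in measure, for every }R\ge1.
\end{equation}

Second, by Lemma~\ref{lem:min}, every pointwise limit of the translates by $2n_j(t)$ is a soliton $S(\lambda_j,x)$. The set of these limits is compact in the topology of pointwise convergence, while $S(\lambda_j,x)\to0$ pointwise as $|x|\to\infty$. So the parameters $x$ that occur form a bounded set. We can therefore choose $x_j(t)=n_j(t)+O(1)$ such that, with $S_j(t)=S(\lambda_j,x_j(t))$,
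\begin{equation}\label{localsol}
\bigl(u(t)-S_j(t)\bigr)_{m+2n_j(t)}\to0\qquad\text{for each }m.
\end{equation}
Lemma~\ref{lem:eigen} gives \eqref{position}, and then \eqref{prim} gives $x_j(t)=c_jt+o(\sqrt t)$.

\emph{Step 2: the size of the remainder.} Take $R=1$. Since $\epsilon_n^2\lesssim D_1t^{-1/2}$ on $W_1$, the function $\|u(t)\|_{1,t,\theta}^2$ differs from $D_1$ by $O(D_1^{3/2}t^{-1/4})$. It is also bounded by $CD_1$. By \eqref{L1} and uniform integrability, it tends to $B^2$ in $L^1(\mu)$. With \eqref{fubini} and \eqref{sumrule}, we get
\begin{equation}\label{split}
\sum_n\vartheta_n\epsilon_n^2\to\|A\|_2^2,\qquad\sum_n(1-\vartheta_n)H_n\to\sum_jE(\lambda_j).
\end{equation}
Fix a finite $N'\le N$, and let $U=\bigcup_{j\le N'}\{|n-n_j(t)|\le L\}$. By \eqref{localsol}, $u-\sum_{j\le N'}S_j$ tends to zero on the sites of $U$. Outside $U$, the $\ell^2$ norms and the energies of these solitons tend to zero as $L\to\infty$, uniformly in $t$. Since $\vartheta=0$ on $U$ for large $t$, the second limit in \eqref{split} gives
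\begin{equation}\label{rest}
\limsup_{L\to\infty}\limsup_{t\to+\infty}\sum_{n\notin U}(1-\vartheta_n)H_n\le\sum_{j>N'}E(\lambda_j).
\end{equation}
We also have $\epsilon_n^2\le\vartheta_n\epsilon_n^2+C(1-\vartheta_n)H_n$. It follows that
\[
\limsup_{t\to+\infty}\Bigl\|u(t)-\sum_{j\le N'}S_j(t)\Bigr\|_{\ell^2}^2\le\|A\|_2^2+C\sum_{j>N'}E(\lambda_j),
\]
with $C$ independent of $N'$. In addition, each $S_j(t)$ tends to zero in $\ell^2(\{|m|\le2t+t^{2/3}\})$. So if $N(t)$ increases to $N$ slowly enough, then $\rho(t)=u(t)-\sum_{j\le N(t)}S_j(t)$ satisfies
\begin{equation}\label{rho}
\limsup_{t\to+\infty}\|\rho(t)\|_{\ell^2}\le\|A\|_2,\qquad\sum_{|m|\le2t+t^{2/3}}|\rho_m(t)-u_m(t)|^2\to0.
\end{equation}
By \eqref{fubini}, statement \eqref{inmeasure} remains true with $\rho(t)$ in place of $u(t)$.

\emph{Step 3: wave packets.} Let $f_t(\theta)=e^{-2it\sin\theta}(\mathcal F\rho(t))(\theta)$. Fix an even real $\omega\in C_c^\infty(\R)$ with $\int\omega=1$ such that $\int\omega(z)e^{-i\xi z}dz\in[0,1]$ for all real $\xi$. The convolution square of an even nonnegative bump of integral one has these properties. Put
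\[
(\mathcal Pf)(\theta)=\int_\R\omega(z)f(\theta+z/\sqrt t)\,dz.
\]
We claim that
\begin{equation}\label{claim}
|\mathcal Pf_t|\to A\quad\text{in measure on }(0,\pi).
\end{equation}
With $s=\sin\theta$, we have
\begin{equation}\label{packet}
e^{2its}(\mathcal Pf_t)(\theta)=\sum_m\rho_m(t)e^{-im\theta}k_t(y_{m/2}),
\end{equation}
where
\[
k_t(y)=\int_\R\omega(z)e^{-2iyz}\exp\Bigl(-2it\bigl(\sin(\theta+z/\sqrt t)-s-z\cos\theta/\sqrt t\bigr)\Bigr)dz.
\]
Integration by parts, as in \cite[Lemma 3.1]{DY}, gives $|k_t(y)|\lesssim(1+|y|)^{-4}$ uniformly in $t\ge1$ and $\theta$. Also, $k_t$ converges uniformly to $k(y)=\int\omega(z)e^{-2iyz+isz^2}dz$.

Let $R\in\N$, and split the sum in \eqref{packet} according to whether $\lfloor m/2\rfloor\in W_R$. By the Cauchy--Schwarz inequality, the outer part is at most
\[
C\sum_{l\ge R}l^{-3}\|\rho(t)\|_{l+1,t,\theta}.
\]
By \eqref{fubini}, its norm in $L^2(\mu)$ is $O(R^{-2})$, uniformly in large $t$. In the inner part, we replace $\rho(t)$ by the nearest $\chi^\beta$. The error is at most $CR\,\delta_R(\rho(t);t,\theta)$, which tends to zero in measure.

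Now write the cosine in $\chi^\beta$ as a sum of two exponentials. One of the resulting sums contains the factor $e^{-2im\theta}$ and tends to zero. The other is a Riemann sum with step $1/(2\sqrt t)$, and its modulus tends to
\[
B(\theta)\Bigl|\int_{-R}^Re^{iy^2/s}k(y)\,dy\Bigr|.
\]
Both limits are uniform in $\beta$. The Fresnel formula $\int e^{iy^2/s-2iyz}dy=\sqrt{\pi s}\,e^{i\pi/4-isz^2}$ shows that the last expression tends to $B(\theta)\sqrt{\pi s}=A(\theta)$ as $R\to\infty$. This proves \eqref{claim}.

Since $\rho(t)$ is real, $f_t(-\theta)=\overline{f_t(\theta)}$, and the same holds for $\mathcal Pf_t$. By \eqref{claim}, Fatou's lemma and \eqref{rho},
\[
\|A\|_2\le\liminf\|\mathcal Pf_t\|_2\le\limsup\|f_t\|_2\le\|A\|_2.
\]
The operator $\mathcal P$ multiplies Fourier coefficients by numbers in $[0,1]$, so
\[
\|f_t-\mathcal Pf_t\|_2^2\le\|f_t\|_2^2-\|\mathcal Pf_t\|_2^2.
\]
Convergence in measure and convergence of the norms together imply convergence in $L^2$. We conclude that
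\begin{equation}\label{strong}
\|f_t-\mathcal Pf_t\|_2\to0,\qquad\bigl\||f_t|-A\bigr\|_2\to0.
\end{equation}

\emph{Step 4: the phase.} Step 3 applies to $L^{-1}\omega(z/L)$ for each fixed $L$. So \eqref{strong} still holds if $\mathcal P$ is built from this function with $L=L(t)\to\infty$ slowly enough. We may assume $L\le t^{1/4}$. For this choice, $\|(\mathcal Pf_t)'\|_2\lesssim\sqrt t/L$.

Divide $(0,\pi)$ into equal arcs of length comparable to $(L/t)^{1/2}$. By the Poincar\'e inequality, $\mathcal Pf_t$ is within $O(L^{-1/2})$ in $L^2(0,\pi)$ of a function that is constant on each arc. Let $\widetilde\beta_t\in[0,2\pi)$ be the argument of this step function, taken to be zero where the function vanishes. By \eqref{strong},
\[
f_t-e^{i\widetilde\beta_t}A\to0\quad\text{in }L^2(0,\pi).
\]
On each arc, multiply $\widetilde\beta_t$ by a smooth cutoff that vanishes near the endpoints and equals one outside a fraction $L^{-1/4}$ of the arc. Extend the result to an odd periodic function $\beta_t$. Then $\|\beta_t'\|_\infty\lesssim L^{-1/4}\sqrt t=o(\sqrt t)$. The set in $(0,\pi)$ where $\beta_t\ne\widetilde\beta_t$ has measure tending to zero, and $A\in L^2$. Hence $\|f_t-e^{i\beta_t}A\|_2\to0$, which is \eqref{resolution}.
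\end{proof}

For the existence theorem, we use matrices that are symmetric under reflection. Their spectral data can be prescribed through the exponential representation of a Herglotz function.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
The set $\{\lambda_j\}$ is bounded and can accumulate only at $\pm1$. Define $\tau\in(0,1]$ from $A$ by \eqref{amp}, and let $\xi=\pi^{-1}\arcsin\sqrt\tau$ on $(-1,1)$. Outside $[-1,1]$, let $\xi$ take the values $0$ and $1$, vanish near $\pm\infty$, and change its value exactly at the points $\lamb da_j$. Put
\[
\Xi(\lambda)=\exp\int_\R\frac{\xi(x)\,dx}{x-\lambda},\qquad b=\frac12\int_\R\xi\,dx>0,\qquad m=\frac1b\cdot\frac{\Xi-1}{\Xi+1}.
\]
The function $\Xi$ maps the upper half-plane into itself, and $\arg\Xi(x+i0)=\pi\xi(x)$ a.e. It is meromorphic outside $[-1,1]$, and its zeros and poles there are exactly the $\lambda_j$. So $m$ also maps the upper half-plane into itself and is meromorphic outside $[-1,1]$. It equals $-1/\lambda+O(\lambda^{-2})$ at infinity, and $\Im m(x+i0)>0$ a.e.\ on $(-1,1)$. Therefore $m$ is the Weyl function of a bounded half-line Jacobi matrix with essential spectrum $[-1,1]$.

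Join two mirror copies of this matrix by the coefficient $b_{-1}=b$. We obtain a two-sided matrix $J$ with $m_+=m_-=m$. Its Green matrix \eqref{green} is diagonal in the basis $\ee_1\pm\ee_2$, with entries
\[
\frac m{1+bm}=\frac{1-\Xi^{-1}}{2b},\qquad\frac m{1-bm}=\frac{\Xi-1}{2b}.
\]
The pair $\delta_0,\delta_{-1}$ is cyclic for $J$, so the eigenvalues of $J$ outside $[-1,1]$ are exactly the $\lambda_j$. By \eqref{green}, the transmission probability of $J$ is
\[
(\Im\Xi)^2/|\Xi|^2=\sin^2\pi\xi=\tau.
\]
Finally, \eqref{sumrule} shows that $J$ has finite energy, and Theorem~\ref{thm:main} applies with $J(0)=J$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the notation of Step 2 in the proof of Theorem~\ref{thm:main}. On $W_1$ we have $n/t=-\cos\theta+O(t^{-1/2})$. So \eqref{L1} gives
\[
\sum_n\varphi(n/t)\vartheta_nH_n\to\frac12\int_0^\pi\varphi(-\cos\theta)B(\theta)^2d\mu,
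\]
and this is the integral in the statement. The sites of $U$ contribute $\sum_{j\le N'}\varphi(c_j)E(\lambda_j)$ as $t\to\infty$ and then $L\to\infty$. What is left is bounded by \eqref{rest}, and we let $N'\to N$.

If $N=0$, the limiting measure has no atoms, and hence $\max_nH_n(t)\to0$. If $N\ge1$, then \eqref{localsol} shows that $\|u(t)\|_\infty$ does not tend to zero.
\end{proof}

\section{Appendix}

\subsection{The sum rule and its case of equality}\label{app:sum}

We use the following theorem of Damanik, Killip and Simon \cite[Section 10]{DKS}; see also \cite[Chapter 4]{Simon}. Consider a half-line block Jacobi matrix with Hermitian $2\times2$ diagonal blocks $\mathsf B_n$ and positive off-diagonal blocks $\mathsf A_n$, $n\ge1$. Suppose its essential spectrum is $[-2,2]$. Let $\mathsf M$ be its Weyl matrix, and let $2\lambda_j$ be its eigenvalues outside $[-2,2]$, counted with multiplicity. Then
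\begin{multline}\label{dks}
\sum_{n\ge1}\Tr\Bigl(\frac14\mathsf B_n^2+\frac12\bigl(\mathsf A_n^2-I-\log\mathsf A_n^2\bigr)\Bigr)\\
=\frac12\sum_jE(\lambda_j)+\frac1\pi\int_0^\pi\log\Bigl(\frac{\sin^2\theta}{\det\Im\mathsf M(2\cos\theta+i0)}\Bigr)\sin^2\theta\,d\theta,
\end{multline}
where both sides may be $+\infty$.

To derive \eqref{sumrule}, pair the sites $n-1$ and $-n$ for $n\ge1$. Then $2J$ becomes a block Jacobi matrix with
\[
\mathsf A_n=\diag(2b_{n-1},2b_{-n-1}),\qquad\mathsf B_n=\diag(2v_{n-1},2v_{-n}),
\]
except that $\mathsf B_1$ has the additional term $2b_{-1}\sigma_1$. The left side of \eqref{dks} equals $\frac12(H(u)+1-r_{-1})$.

Let $\mathsf G(\lambda)$ be the restriction of $(J-\lambda)^{-1}$ to the span of $\delta_0,\delta_{-1}$. By the Schur complement formula and \eqref{tau},
\begin{equation}\label{green}
\mathsf G=\begin{pmatrix}1/m_+&b_{-1}\\b_{-1}&1/m_-\end{pmatrix}^{-1},\qquad4b_{-1}^2\det\Im\mathsf G(\lambda+i0)=\tau(\lambda).
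\end{equation}
Since $\mathsf M(2\lambda)=\mathsf G(\lambda)/2$, we get $\det\Im\mathsf M=e^{r_{-1}}\tau/4$. We also have
\[
\frac1\pi\int_0^\pi\log(4\sin^2\theta)\sin^2\theta\,d\theta=\frac12.
\]
So the last term of \eqref{dks} equals $\frac12(1-r_{-1})+\frac14\|A\|_2^2$. This proves \eqref{sumrule} for every $J$ with essential spectrum $[-1,1]$, whether or not the energy is finite.

The proof of the next lemma uses the classical commutation method \cite[Chapter 11]{Teschl}.

\begin{lemma}\label{lem:min}
Let $u\in\ell^2(\Z)$, and let $\lambda\notin[-1,1]$ be an eigenvalue of its Jacobi matrix. Then $H(u)\ge E(\lambda)$. If equality holds, then $u=S(\lambda,x)$ for some $x\in\R$. Conversely, $H(S(\lambda,x))=E(\lambda)$ for all $x$.
\end{lemma}

\begin{proof}
The inequality follows from \eqref{sumrule}. In the case of equality, $\lambda$ is the only eigenvalue outside $[-1,1]$. Replacing $p$ by $-p$ if necessary, we may assume that $\lambda=-\cosh\kappa$. Then $\lambda$ is the bottom of the spectrum, so the eigenvector can be chosen with $(-1)^n\psi_n>0$. Put
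\[
U_n=-2b_n\psi_{n+1}/\psi_n>0,\qquad V_n=-2b_{n-1}\psi_{n-1}/\psi_n>0.
\]
Then $p_n=2\cosh\kappa-U_n-V_n$ and $e^{-r_n}=U_nV_{n+1}$. By Lemma~\ref{lem:jost}, $V_n\to e^{\pm\kappa}$ as $n\to\pm\infty$.

Let $\phi(V)=V^2/2-2V\cosh\kappa+\log V$. A direct computation gives
\[
H_n=\phi(V_n)-\phi(V_{n+1})+\tfrac12(U_n+V_{n+1}-2\cosh\kappa)^2+\bigl(U_nV_n-1-\log(U_nV_n)\bigr).
\]
The telescoping part sums to $\phi(e^{-\kappa})-\phi(e^\kappa)=E(\lambda)$, and the other two terms are nonnegative. So equality forces
\[
U_n=1/V_n,\qquad V_{n+1}+1/V_n=2\cosh\kappa.
\]
Thus $V_n=a_n/a_{n-1}$, where $a$ is a positive solution of $a_{n+1}+a_{n-1}=2a_n\cosh\kappa$. In view of the limits of $V_n$, it is a multiple of $\cosh\kappa(n-x)$ for some $x$. Now $p_n=V_{n+1}-V_n$ and $e^{-r_n}=V_{n+1}/V_n$, which is \eqref{soliton}. The same identity, applied to these $U_n$ and $V_n$, proves the converse.
\end{proof}

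\subsection{Two lemmas from complex analysis}\label{app:complex}

The first lemma is an elementary case of Levinson's normal family theorem.

\begin{lemma}\label{lem:levinson}
Let $f$ be analytic near the closed unit disk, with $|f(z)|\le e^{C/|\Im z|}$ at its nonreal points, where $C>0$. Then $|f(z)|\le e^{6C}$ for $|z|\le1/2$.
\end{lemma}

\begin{proof}
On the sides of the square with vertices $\pm1,\pm i$, we have
\[
\Re\frac2{1-z^2}=\Re\frac1{1-z}+\Re\frac1{1+z}\ge\frac1{2|\Im z|}.
\]
The function $f(z)\exp(-4C/(1-z^2))$ extends continuously to the closed square, with value zero at $\pm1$. Its modulus is at most one on the boundary, and hence inside. The square contains the disk $|z|\le1/2$, where $4/|1-z^2|\le6$.
\end{proof}

The second lemma is a form of the Landau--Zener formula.

\begin{lemma}\label{lem:weber}
Let $s>0$, $\alpha\in\R$ and $g\in\Cx$. Let $\Psi=(\Psi^+,\Psi^-)$ be an invertible matrix solution of
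\begin{equation}\label{weber}
\Psi'(z)=\begin{pmatrix}i(\alpha-sz)&-sg\\-s\bar g&-i(\alpha-sz)\end{pmatrix}\Psi(z).
\end{equation}
Suppose that $\Psi(z)e^{isz^2\sigma_3/2}$ is bounded for $\pi/4\le\arg z\le3\pi/4$. Then
\[
\alpha=0,\qquad-\frac{[\Psi^+(0)][\Psi^-(0)]}{|\det\Psi(0)|^2}=e^{-\pi s|g|^2}.
\]
\end{lemma}

\begin{proof}
Put $\zeta=z-\alpha/s$ and $\nu=s|g|^2/2$. The two components of a solution satisfy Weber's equations $f''=(s^2|g|^2\mp is-s^2\zeta^2)f$. The parabolic cylinder functions have the expansion $D_a(w)=w^ae^{-w^2/4}(1+O(w^{-2}))$ in closed subsectors of $|\arg w|<3\pi/4$, and it may be differentiated \cite[\S12.9]{DLMF}. So \eqref{weber} has solutions
\begin{align*}
\Upsilon^+&=e^{-is\zeta^2/2}\zeta^{i\nu}\bigl(\ee_1+O(\zeta^{-1})\bigr),&0&<\arg\zeta<3\pi/2,\\
\Upsilon^-&=e^{is\zeta^2/2}\zeta^{-i\nu}\bigl(\ee_2+O(\zeta^{-1})\bigr),&-\pi/2&<\arg\zeta<\pi,
\end{align*}
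with errors that are uniform in closed subsectors. For $g=0$, this is immediate.

The determinant of two solutions is constant, and $[\,\cdot\,]$ is constant along each solution for real $z$. Letting $\zeta\to\infty$ with argument $\pi/2$, $\pi$ and $0$ in turn, we find
\[
\det(\Upsilon^+,\Upsilon^-)=1,\qquad[\Upsilon^+]=e^{-2\pi\nu},\qquad[\Upsilon^-]=-1\qquad\text{on }\R.
\]
Both $\Psi^+$ and $\Upsilon^+$ tend to zero along $\arg z=3\pi/4$, so they are proportional. The same is true of $\Psi^-$ and $\Upsilon^-$, by considering $\arg z=\pi/4$. This proves the second formula. It also shows that $|\Psi^\pm(i\varrho)|$ is comparable to $e^{\mp\alpha\varrho}$ as $\varrho\to+\infty$. Both columns are bounded on this ray, so $\alpha=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHW} G.~N. Benes, A. Hoffman, and C.~E. Wayne, \emph{Asymptotic stability of the Toda $m$-soliton}, J. Math. Anal. Appl. 386 (2012), 445--460.

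\bibitem{BD1} R. Bessonov and S. Denisov, \emph{Zero sets, entropy, and pointwise asymptotics of orthogonal polynomials}, J. Funct. Anal. 280 (2021), 109002.

\bibitem{BD2} R. Bessonov and S. Denisov, \emph{Szeg\H o condition, scattering, and vibration properties of Krein strings}, Invent. Math. 234 (2023), 291--373.

\bibitem{Chen} X. Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

\bibitem{DKS} D. Damanik, R. Killip, and B. Simon, \emph{Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. 171 (2010), 1931--2010.

\bibitem{DS} D. Damanik and B. Simon, \emph{Jost functions and Jost solutions for Jacobi matrices, I. A necessary and sufficient condition for Szeg\H o asymptotics}, Invent. Math. 165 (2006), 1--50.

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999), 341--347.

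\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993), 295--368.

\bibitem{Den} S.~A. Denisov, \emph{Pointwise behavior of $SU(1,1)$ nonlinear Fourier transform}, arXiv:2605.25108.

\bibitem{DY} S.~A. Denisov and G. Young, \emph{Wave operators for Jacobi matrices}, arXiv:2604.18442.

\bibitem{ELS} B. Eichinger, M. Luki\'c, and B. Simanek, \emph{An approach to universality using Weyl $m$-functions}, arXiv:2108.01629.

\bibitem{Flaschka} H. Flaschka, \emph{The Toda lattice. II. Existence of integrals}, Phys. Rev. B 9 (1974), 1924--1925.

\bibitem{Its} A.~R. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. 24 (1981), 452--456.

\bibitem{Kam} S. Kamvissis, \emph{On the long time behavior of the doubly infinite Toda lattice under initial data decaying at infinity}, Comm. Math. Phys. 153 (1993), 479--519.

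\bibitem{KS} R. Killip and B. Simon, \emph{Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

\bibitem{KT} H. Kr\"uger and G. Teschl, \emph{Long-time asymptotics of the Toda lattice for decaying initial data revisited}, Rev. Math. Phys. 21 (2009), 61--109.

\bibitem{Miz} T. Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. 288 (2009), 125--144.

\bibitem{MP} T. Mizumachi and R.~L. Pego, \emph{Asymptotic stability of Toda lattice solitons}, Nonlinearity 21 (2008), 2099--2111.

\bibitem{NH} V.~Yu. Novokshenov and I.~T. Habibullin, \emph{Nonlinear differential-difference schemes integrable by the method of the inverse scattering problem. Asymptotics of the solution for $t\to\infty$}, Soviet Math. Dokl. 23 (1981), 304--307.

\bibitem{DLMF} F.~W.~J. Olver, D.~W. Lozier, R.~F. Boisvert, and C.~W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

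\bibitem{Simon} B. Simon, \emph{Szeg\H o's Theorem and Its Descendants}, Princeton University Press, 2011.

\bibitem{Teschl} G. Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, American Mathematical Society, 2000.

\end{thebibliography}

\end{document}
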